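\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{open}{Open Problem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\va}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Boundary Controllability of the Korteweg-de Vries Equation\\ at Critical Lengths and for Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Korteweg-de Vries equation on $(0,L)$ with the boundary inputs $y(0,t)$, $y_x(L,t)$ and $y_{xx}(L,t)$. Cerpa, Rivas and Zhang proved that this system is locally exactly controllable. When $y_x(L,t)$ is the only input, their theorem excludes an infinite set of \emph{critical lengths}. We show that this single input gives local exact controllability in large time for every length, with at most two exceptions, and that a waiting time is needed at each critical length. When all three inputs act, we remove the smallness assumption: for every $L$, any state in $L^2(0,L)$ can be steered to any other in an \emph{arbitrarily short time}. For this we send a train of fast solitons through the interval, whose accumulated phase shifts carry the initial state out of it.
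\end{abstract}

\medskip
{\bf AMS subject classifications.} 93B05, 35Q53, 37K35

\section{Introduction}

The control system considered here is the Korteweg-de Vries (KdV) equation on a bounded interval, driven through the boundary conditions of Colin and Ghidaglia \cite{CG}:
\begin{equation}\label{kdv}
\begin{cases}
y_t+y_x+y_{xxx}+yy_x=0, & (x,t)\in(0,L)\times(0,T),\\
y(0,t)=h_1(t),\ y_x(L,t)=h_2(t),\ y_{xx}(L,t)=h_3(t), & t\in(0,T).
\end{cases}
\end{equation}
Solutions and inputs are real, and are taken in the spaces
\[
X_T=C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L)),\qquad
\mathcal H_T=H^{\frac13}(0,T)\times L^2(0,T)\times H^{-\frac13}(0,T).
\]
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2(0,L)$.

\medskip
{\bf Exact Control Problem:} \emph{For which $L$, $T$ and $y_0,y_T\in L^2(0,L)$ do some inputs produce a solution $y\in X_T$ of \eqref{kdv} with}
\begin{equation}\label{ends}
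y|_{t=0}=y_0,\qquad y|_{t=T}=y_T\ ?
\end{equation}

The main result of Cerpa, Rivas and Zhang \cite{CRZ} concerns the system with the single input $h_2$,
\begin{equation}\label{one}
\begin{cases}
y_t+y_x+y_{xxx}+yy_x=0, & (x,t)\in(0,L)\times(0,T),\\
y(0,t)=0,\ y_x(L,t)=h_2(t),\ y_{xx}(L,t)=0, & t\in(0,T).
\end{cases}
\end{equation}
Let $\FF$ be the set of those $L>0$ for which there are $z_1,z_2,z_3\in\CC\setminus\{0\}$ with
\begin{equation}\label{F}
z_1+z_2+z_3=0,\qquad z_1z_2+z_2z_3+z_3z_1=L^2,\qquad
\frac{e^{z_1}}{z_1^2}=\frac{e^{z_2}}{z_2^2}=\frac{e^{z_3}}{z_3^2}.
\end{equation}
These are the lengths at which the linearization of \eqref{one} at the origin is not controllable.

\medskip
\noindent{\bf Theorem A} (\cite[Theorem 1.1]{CRZ}): \emph{If $L\notin\FF$ and $T>0$, there is $\delta>0$ such that, whenever $\|y_0\|+\|y_T\|\le\delta$, some $h_2\in L^2(0,T)$ produces a solution $y\in X_T$ of \eqref{one} satisfying \eqref{ends}.}

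\medskip
With three inputs there are no critical lengths, and the origin may be replaced by a smooth trajectory.

\medskip
\noindent{\bf Theorem B} (Zhang \cite{Zh}; \cite[Theorem 1.7]{CRZ}): \emph{Let $L,T>0$, and let $w\in C^\infty(\R;H^\infty(\R))$ solve $w_t+w_x+w_{xxx}+ww_x=0$. There is $\delta>0$ such that, whenever $\|y_0-w(\cdot,0)\|+\|y_T-w(\cdot,T)\|\le\delta$, some $(h_1,h_2,h_3)\in\mathcal H_T$ produces a solution $y\in X_T$ of \eqref{kdv} satisfying \eqref{ends}.}

\medskip
It is asked in \cite[Open Problems 5.1--5.3]{CRZ} what happens for $L\in\FF$, whether the data may be large, and whether large data can be controlled in a short time. Most work on questions of this kind deals with the same equation under the boundary conditions
\begin{equation}\label{dir}
y(0,t)=g_1(t),\qquad y(L,t)=g_2(t),\qquad y_x(L,t)=g_3(t).
\end{equation}

For the input $g_3$ alone, the critical lengths were found by Rosier \cite{Ro}. Coron and Cr\'epeau \cite{CC} introduced power series expansions to treat them, and Cerpa \cite{Ce} and Cerpa and Cr\'epeau \cite{CeCr} used the quadratic term to obtain controllability in large time. Obstructions in small time are due to Coron, Koenig and Nguyen \cite{CKN} and to Niu and Xiang \cite{NX}. A recent preprint of Zhuo and Liu \cite{ZL} uses the Lax operator to exclude local controllability in any time when $L$ is a multiple of $2\pi$. This conflicts with the statements of \cite{CC,CeCr} for those lengths; no theorem of these papers is used below.

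The work closest to ours on critical lengths is that of Nguyen \cite{Ng}, for the input $g_2$ alone. He showed that the unreachable space is a line and that local null controllability fails in small time. He also reduced controllability in large time to a sign condition, which he checked numerically for the first four critical lengths. To our knowledge, nothing has been proved for \eqref{one} when $L\in\FF$.

For large data, three boundary inputs are known to suffice in a time which depends on the size of the data; see \cite[Theorem 5.3]{CRZ}, which rests on \cite{LRZ}. Chapouly \cite{Ch} obtained global controllability in any time after adding a fourth control, a force $a(t)$ acting on the whole interval. Gagnon \cite{Ga} used $N$-soliton solutions to drive the fluid particles out of the interval in a short time, starting and ending at rest. He records the global exact controllability of the state in any time, by the three inputs \eqref{dir}, as an open problem.

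\medskip
We begin with the system \eqref{one}. Proposition \ref{crit} below shows that $\FF$ is an unbounded sequence $L_0<L_1<L_2<\cdots$ with $L_1<3\pi$. Approximately, $L_0=2.53$, $L_1=9.04$ and $L_2=15.4$. Our first theorem reduces the infinite exceptional set of Theorem A to at most two points.

\begin{theo}\label{th1}
Let $L\in\FF\setminus\{L_0,L_1\}$. There is $T_*>0$ such that for every $T>T_*$ the following holds with some $\delta,C>0$. Whenever $\|y_0\|+\|y_T\|\le\delta$, there is $h_2\in L^2(0,T)$ for which \eqref{one} has a solution $y\in X_T$ satisfying \eqref{ends} and
\[
\|h_2\|_{L^2(0,T)}+\|y\|_{X_T}\le C\,(\|y_0\|+\|y_T\|)^{1/2}.
\]
Consequently \eqref{one} is locally exactly controllable in large time for every $L\notin\{L_0,L_1\}$, and in particular for every $L\ge3\pi$.
\end{theo}

We do not decide the large time problem for $L_0$ and $L_1$. The waiting time, on the other hand, is needed at every critical length. In the next statement $\va$ is the function of Proposition \ref{crit}, which spans the direction missed by the linearized system.

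\begin{theo}\label{th2}
Let $L\in\FF$ and $R>0$. There are $T_0,\eta_0>0$ such that, for $0<T\le T_0$ and $0<\eta\le\eta_0$, no solution of \eqref{one} with $\|y\|_{X_T}\le R$ satisfies $y|_{t=0}=0$ and $y|_{t=T}=\eta\va$.
\end{theo}

When all three inputs act, no condition on the length, the time or the data is needed.

\begin{theo}\label{th3}
Let $L>0$, $T>0$ and $y_0,y_T\in L^2(0,L)$ be arbitrary. There is $(h_1,h_2,h_3)\in\mathcal H_T$ for which \eqref{kdv} has a solution $y\in X_T$ satisfying \eqref{ends}. The same is true for the boundary conditions \eqref{dir}, with $g_1,g_2\in H^{\frac13}(0,T)$ and $g_3\in L^2(0,T)$.
\end{theo}

This answers Open Problems 5.2 and 5.3 of \cite{CRZ} for three inputs, and the problem stated in \cite{Ga}. In particular, the interior force in the exact controllability theorem of \cite{Ch} can be dropped.

\medskip
Theorems \ref{th1} and \ref{th2} depend on the sign of a quadratic form. Following \cite{CKN,Ng}, we study it frequency by frequency, and we take from \cite{Ng} the use of a shifted line in the complex plane on which the form is diagonal. The difficulty is to find a frequency where its sign differs from the one at infinity. We do so by an identity which reduces the form to boundary values.

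Theorem \ref{th3} exploits the classical phase shift which a soliton imposes on the waves it overtakes (see, for instance, \cite{AK}). A soliton of large speed $4\kappa^2$ moves the rest of the solution to the left by about $2/\kappa$. Solitons with $\kappa=n+1,\dots,Mn$ should therefore move it by about $2\log M$, while for large $n$ they all cross the interval almost at once. Flushing the state out of the domain is in the spirit of Coron's return method \cite{Co}, and trains of fast solitons were used for control in \cite{Ga}. What we add is that such a train, superposed on an arbitrary smooth solution by the Darboux--Crum formula, acts on that solution in the limit as an exact translation.

Section \ref{sec2} collects the facts we need about the linearized equation, its adjoint and the Lax pair. Section \ref{sec3} treats the linear control system at a critical length, and the three theorems are proved in Section \ref{sec4}. Section \ref{sec5} lists some remaining questions. Three technical proofs are postponed to the appendices.

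\section{Linear estimates}\label{sec2}

\subsection{The forward linear system}

Consider
\begin{equation}\label{lin}
\begin{cases}
y_t+y_x+y_{xxx}=f,\qquad y(x,0)=y_0(x),\\
y(0,t)=h_1(t),\quad y_x(L,t)=h_2(t),\quad y_{xx}(L,t)=h_3(t).
\end{cases}
\end{equation}

\begin{prop}[{\cite[Proposition 2.1]{CRZ}}]\label{wp}
For $y_0\in L^2(0,L)$, $(h_1,h_2,h_3)\in\mathcal H_T$ and $f\in L^1(0,T;L^2(0,L))$, problem \eqref{lin} has a unique solution $y\in X_T$, and $y$ is a bounded linear function of the data.
\end{prop}

The same holds for \eqref{dir} with inputs in $H^{\frac13}\times H^{\frac13}\times L^2$ \cite[Proposition 2.3]{CRZ}. When $h_1=h_3=0$ we denote the solution of \eqref{lin} by $S(y_0,h_2,f)$, and $W_0(t)$ denotes the semigroup of the homogeneous problem. A solution of the nonlinear system is a function $y\in X_T$ which solves \eqref{lin} with $f=-yy_x$. This makes sense because
\begin{equation}\label{bil}
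\|uv_x\|_{L^1(0,T;L^2(0,L))}\le C\|u\|_{L^2(0,T;H^1(0,L))}\|v\|_{L^2(0,T;H^1(0,L))}.
\end{equation}
Applied on short time intervals, \eqref{bil} also shows that such a solution is determined by its data.

The controls in Theorem \ref{th3} will be traces of a solution on a larger interval. The next lemma is proved in the appendices.

\begin{lemm}\label{trace}
Let $J\supset[0,L]$ be a bounded open interval, and let $y\in C([0,T];L^2(J))\cap L^2(0,T;H^1(J))$ satisfy $y_t+y_x+y_{xxx}+yy_x=0$ in the sense of distributions. Then
\[
\partial_x^jy\in C\big([0,L]_x;H^{\frac{1-j}3}(0,T)\big),\qquad j=0,1,2.
\]
The restriction of $y$ to $(0,L)$ solves \eqref{kdv}, and also the problem with conditions \eqref{dir}, with its traces as inputs.
\end{lemm}

\subsection{The backward adjoint system at a critical length}

The function $\psi(t)=W_0(T-t)^*\psi_T$ solves
\[
\psi_t+\psi_x+\psi_{xxx}=0,\qquad \psi(0,t)=\psi_x(0,t)=\psi(L,t)+\psi_{xx}(L,t)=0,\qquad \psi|_{t=T}=\psi_T .
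\]
It is proved in \cite[Section 2.2]{CRZ} that $\psi\in X_T$, $\psi_x(L,\cdot)\in L^2(0,T)$ and $\psi(L,\cdot)\in H^{\frac13}(0,T)$ depend boundedly on $\psi_T\in L^2(0,L)$, and that
\begin{equation}\label{obs}
\|\psi_T\|^2\le\|\psi_x(L,\cdot)\|^2_{L^2(0,T)}+\frac1T\|\psi\|^2_{L^2((0,L)\times(0,T))}+\|\psi(L,\cdot)\|^2_{L^2(0,T)}.
\end{equation}
The modes which are not seen by $\psi_x(L,\cdot)$ lie in
\[
E=\{\phi\in H^3(0,L;\CC):\ \phi(0)=\phi'(0)=\phi'(L)=\phi(L)+\phi''(L)=0\}.
\]
They are described by the following proposition, also proved in the appendices. It is the counterpart for $\FF$ of the description given in \cite{Ng} for the input $g_2$.

\begin{prop}\label{crit}
For $a\ge0$ put $\gamma(a)=\sqrt{4e^{3a}-1}$ and $F(a)=a\gamma(a)-2\arctan\gamma(a)$.
\begin{itemize}
\item[(i)] For each integer $n\ge0$ the equation $F(a)=2\pi n$ has exactly one root $a_n>0$. The set $\FF$ consists of the numbers $L_n=2a_n\sqrt{e^{3a_n}-1}$. They increase to infinity, and $L_n<(2n+1)\pi$.
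\item[(ii)] Let $L=L_n$, $\nu=2a_n/L$ and $p=\nu+\nu^3$. Define $\va$ by
\[
\va'''+\va'+p\va=0,\qquad \va(0)=\va'(0)=0,\quad \va''(0)=1 .
\]
Then $\va\in E$ and $\va(L)>0$. Every eigenfunction of $\partial_x^3+\partial_x$ in $E$ is a multiple of $\va$, and no $\phi\in E$ satisfies $\phi'''+\phi'+p\phi=\va$.
\item[(iii)] If $n\ge2$, then $L>15.3$ and $0<p<\frac16$.
\end{itemize}
\end{prop}

\subsection{The Lax pair}\label{lax}

The substitution $y(x,t)=-6q(x-t,t)$ turns the KdV equation into
\begin{equation}\label{q}
q_t+q_{xxx}-6qq_x=0,
\end{equation}
which is the compatibility condition of the linear system
\begin{equation}\label{pair}
\psi_{xx}=(q+k^2)\psi,\qquad \psi_t=(2q-4k^2)\psi_x-q_x\psi .
\end{equation}
We need estimates for \eqref{pair} which depend only on the $L^2$ norm of $q$. In this subsection $R\ge1$ is fixed and $k$ is real, \emph{of either sign}, with $|k|\ge16R^2$. The first two lemmas do not involve time. The Riccati equation below is Gardner's form of the Miura transformation \cite{MGK}.

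\begin{lemm}\label{ric}
Let $q\in H^\infty(\R)$ be real with $\|q\|_{L^2(\R)}\le R$. The equation
\begin{equation}\label{riccati}
r'+2kr+r^2=q
\end{equation}
has exactly one real solution $r=r_k[q]$ in $H^1(\R)$. It belongs to $H^\infty(\R)$, and $|r|\le\frac14$. The function $D_kq:=q-2r'$ satisfies
\begin{equation}\label{shift}
\|D_kq\|_{L^2(\R)}=\|q\|_{L^2(\R)},\qquad \|D_kq-q(\cdot-1/k)\|_{H^{-2}(\R)}\le CRk^{-2},
\end{equation}
where $C$ is an absolute constant.
\end{lemm}

\begin{proof}
The operator $(\partial_x+2k)^{-1}$ is a convolution whose kernel has $L^1$ norm $1/(2|k|)$ and $L^2$ norm $1/(2|k|^{1/2})$. Hence $r\mapsto(\partial_x+2k)^{-1}(q-r^2)$ maps the set
\[
\{r:\ \|r\|_{L^2(\R)}\le R/|k|,\ \|r\|_{L^\infty(\R)}\le\tfrac14\}
\]
into itself, and is a contraction there for the $L^2$ norm. Its fixed point solves \eqref{riccati}, and the equation gives $r\in H^\infty(\R)$. If $\tilde r\in H^1(\R)$ is another solution, then $e=r-\tilde r$ is bounded and $e'+(2k+r+\tilde r)e=0$. The coefficient tends to $2k\ne0$ at both ends of the line, so $e=0$.

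We have $q=r'+(2kr+r^2)$ and $D_kq=-r'+(2kr+r^2)$. Since $r'$ is orthogonal to $2kr+r^2$, the two norms agree. Differentiating \eqref{riccati} gives
\[
D_kq=q-k^{-1}q'+k^{-1}\big(r''+(r^2)'\big).
\]
The last term is $O(Rk^{-2})$ in $H^{-2}(\R)$. So is $q(\cdot-1/k)-q+k^{-1}q'$, by Taylor's formula.
\end{proof}

Call $\psi$ a \emph{$k$-wave of $q$} if it has no zero and $\psi'/\psi=k+r_k[q]$. By the uniqueness just proved, the $k$-waves are exactly the real solutions of $\psi''=(q+k^2)\psi$ which have no zero and satisfy $\psi'/\psi-k\in H^1(\R)$. We write $\mathrm{Wr}$ for the Wronskian in $x$.

\begin{lemm}\label{wr}
Let $q$ be as in Lemma \ref{ric}. Let $k_1,\dots,k_N$ be distinct integers with $|k_j|\ge16R^2$, and let $\psi_j$ be a $k_j$-wave of $q$. Then $\Theta=\mathrm{Wr}(\psi_1,\dots,\psi_N)$ satisfies
\begin{gather}
\Theta=\prod_j\psi_j\,\prod_{i<j}\big(k_j-k_i+\theta_{ij}(x)\big)\quad\text{with }|\theta_{ij}|\le\tfrac12,\label{w1}\\
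|\partial_x\log|\Theta||\le\sum_j(|k_j|+1),\qquad q-2\partial_x^2\log|\Theta|=D_{k_N}\cdots D_{k_1}q .\label{w2}
\end{gather}
\end{lemm}

\begin{proof}
The case $N=1$ follows from the definitions. For $N>1$ we have $\Theta=\psi_1\mathrm{Wr}(\tilde\psi_2,\dots,\tilde\psi_N)$, where
\[
\tilde\psi_j=\psi_1(\psi_j/\psi_1)'=\big(k_j-k_1+r_{k_j}[q]-r_{k_1}[q]\big)\psi_j .
\]
The bracket differs from the nonzero integer $k_j-k_1$ by at most $\frac12$. Thus $\tilde\psi_j$ has no zero, and $\tilde\psi_j'/\tilde\psi_j-k_j\in H^1(\R)$. Differentiating twice gives Darboux's relation $\tilde\psi_j''=(D_{k_1}q+k_j^2)\tilde\psi_j$. So $\tilde\psi_j$ is a $k_j$-wave of $D_{k_1}q=q-2\partial_x^2\log|\psi_1|$. This potential has the same $L^2$ norm as $q$, and all three statements follow by induction with the same $R$.
\end{proof}

\begin{lemm}\label{time}
Let $q\in C^\infty(\R;H^\infty(\R))$ be a real solution of \eqref{q} with $\|q(\cdot,t)\|_{L^2(\R)}\le R$. Then \eqref{pair} has a smooth positive solution $\psi_k$ such that $\psi_k(\cdot,t)$ is a $k$-wave of $q(\cdot,t)$ for every $t$. Uniformly on compact subsets of $\R^2$,
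\begin{equation}\label{growth}
\log\psi_k(x,t)=-4k^3t+O(k^2)\qquad\text{as }|k|\to\infty .
\end{equation}
\end{lemm}

\begin{proof}
Put $m=k+r_k[q(\cdot,t)]$ and $G=(2q-4k^2)m-q_x$. The operator $\partial_x+2m$ is an isomorphism from $H^{j+1}(\R)$ onto $H^j(\R)$ for every $j\ge0$. By the implicit function theorem, $m-k\in C^\infty(\R;H^\infty(\R))$. From $m_x+m^2=q+k^2$ one finds
\[
(\partial_x+2m)m_t=q_t,\qquad (\partial_x+2m)G_x=6qq_x-q_{xxx}.
\]
Hence $m_t=G_x$. Define $\psi_k$ by $d\log\psi_k=m\,dx+G\,dt$ and $\psi_k(0,0)=1$. It solves \eqref{pair}, and \eqref{growth} follows from $|m-k|\le\frac14$.
\end{proof}

\section{Linear control systems}\label{sec3}

Throughout this section $L=L_n\in\FF$, and $p,\va$ are as in Proposition \ref{crit}. Integration by parts shows that $y=S(y_0,h_2,f)$ satisfies
\begin{equation}\label{mom}
\frac{d}{dt}(y,\va)=-p\,(y,\va)+(f,\va),
\end{equation}
whatever $h_2$ is. In the linear system the component along $\va$ is therefore not controlled. All the others are.

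\begin{prop}\label{perp}
There is $T_1>0$ such that for each $T\ge T_1$ there is a bounded linear operator $\Psi_T:\va^\perp\to L^2(0,T)$ with $S(0,\Psi_Tv,0)|_{t=T}=v$ for all $v\in\va^\perp$.
\end{prop}

\begin{proof}
We use the compactness--uniqueness argument of \cite{Ro,CRZ}. The adjoint of $h_2\mapsto S(0,h_2,0)|_{t=T}$ is the map $\psi_T\mapsto\psi_x(L,\cdot)$. The last two terms in \eqref{obs} come from compact operators, by the Aubin--Lions lemma and the compactness of $H^{\frac13}(0,T)\subset L^2(0,T)$. So this adjoint has closed range and a finite dimensional kernel $\mathcal K_T$, and the states reachable from $0$ form $\mathcal K_T^\perp$.

The spaces $\mathcal K_T$ decrease as $T$ grows, so they equal a fixed space $\mathcal K\ni\va$ for $T\ge T_1$. Since $W_0(t)^*\mathcal K_{T_1+t}\subset\mathcal K_{T_1}$, this finite dimensional space is invariant under $W_0(t)^*$. It therefore lies in the domain of the generator $\partial_x^3+\partial_x$ and is invariant under it. Its elements also satisfy $\phi'(L)=0$, so $\mathcal K\subset E$. By Proposition \ref{crit}(ii), the generator has no eigenvector or generalized eigenvector in the complexification of $\mathcal K$ besides the multiples of $\va$. Thus $\mathcal K=\R\va$.
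\end{proof}

For complex $V\in H^1(0,L)$ and for $y\in X_T$, set
\[
B(V)=\int_0^L|V|^2\va'\,dx-\va(L)|V(L)|^2,\qquad Q_T(y)=\int_0^Te^{pt}B(y(\cdot,t))\,dt .
\]
Then $Q_T$ is a continuous quadratic form on $X_T$. By \eqref{mom}, every solution of \eqref{one} satisfies
\begin{equation}\label{mom2}
e^{pT}(y(\cdot,T),\va)=(y_0,\va)+\tfrac12Q_T(y).
\end{equation}
The main result of this section says that $Q_T$ takes both signs on closed trajectories of the linear system.

\begin{prop}\label{loops}
Let $n\ge2$. There is $T_*\ge 2T_1$ such that for every $T>T_*$ there are $h^\pm\in L^2(0,T)$ for which $y^\pm=S(0,h^\pm,0)$ satisfy
\[
y^\pm|_{t=T}=0,\qquad Q_T(y^-)<0<Q_T(y^+).
\]
\end{prop}

The two signs come from two lemmas on the problem
\begin{equation}\label{ode}
V'''+V'+sV=g,\qquad V(0)=V''(L)=0,\qquad s=-\tfrac p2+i\tau,\quad\tau\in\R .
\end{equation}
As there are only two boundary conditions, it has nonzero solutions for $g=0$.

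\begin{lemm}\label{high}
Let $n\ge0$. There are $c,C,\tau_0>0$ such that, for $|\tau|\ge\tau_0$ and $g\in L^2(0,L)$, every solution of \eqref{ode} satisfies
\[
B(V)+c\|V\|^2\le C|\tau|^{-4/3}\|g\|^2_{L^1(0,L)} .
\]
\end{lemm}

\begin{proof}
By conjugation we may assume $\tau=\rho^3$ with $\rho\to+\infty$. The roots of $\la^3+\la+s$ are $\la_j=i\rho e^{2\pi ij/3}+O(1/\rho)$, $j=0,1,2$. Thus $\re\la_0\to0$, $\re\la_1\to-\infty$ and $\re\la_2\to+\infty$. With $x_0=x_1=0$ and $x_2=L$, the function
\[
Z(x)=\sum_{j=0}^2\frac1{3\la_j^2+1}\int_{x_j}^xe^{\la_j(x-\xi)}g(\xi)\,d\xi
\]
solves the differential equation. It satisfies $|Z|+\rho^{-2}|Z''|\le C\ep$, where $\ep=\rho^{-2}\|g\|_{L^1(0,L)}$. Write $V=Z+c_0e^{\la_0x}+c_1e^{\la_1x}+c_2e^{\la_2(x-L)}$. The boundary conditions read
\begin{align*}
c_1+c_2e^{-\la_2L}&=-c_0-Z(0),\\
c_2+c_1(\la_1/\la_2)^2e^{\la_1L}&=-c_0(\la_0/\la_2)^2e^{\la_0L}-\la_2^{-2}Z''(L).
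\end{align*}
Solving for $c_1,c_2$ gives $V=c_0Y+O(\ep)$ uniformly on $[0,L]$, where $Y$ depends only on $\tau$ and
\[
Y(x)=e^{\la_0x}-(1+o(1))e^{\la_1x}-(e^{-2\pi i/3}+o(1))e^{\la_0L}e^{\la_2(x-L)} .
\]
The functions $Y$ are uniformly bounded, $|Y(x)|\to1$ for $0<x<L$, and $|Y(L)|^2\to3$. Hence $B(Y)\to-2\va(L)<0$. For large $\rho$ we get $B(V)\le-\va(L)|c_0|^2+C\ep^2$ and $\|V\|^2\le C(|c_0|^2+\ep^2)$, which give the claim.
\end{proof}

\begin{lemm}\label{pos}
Let $n\ge2$. For some $\tau\ne0$, problem \eqref{ode} with $g=0$ has a solution $Y$ such that $B(Y)>0$.
\end{lemm}

\begin{proof}
We first reduce $B$ to boundary values. Let $Y$ solve \eqref{ode} with $g=0$. Put $U=-(Y+Y'')/s$ and $m=|U|^2$. Then $U'=Y$ and $U'''+U'+sU=0$. Since $2\re s=-p$, it follows that
\[
m''=2|Y|^2+2\re(\bar UY'),\qquad m'''+m'-pm=3(|Y|^2)' .
\]
Together with the equation of $\va$, this gives
\[
\frac{d}{dx}\Big[m(\va+\va'')-m'\va'+(m''-3|Y|^2)\va\Big]=-3|Y|^2\va' .
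\]
Integrate over $(0,L)$, and use $\va\in E$, $\va''(0)=1$ and $U(L)=-Y(L)/s$. The result is
\begin{equation}\label{ident}
3B(Y)=|U(0)|^2+2\va(L)\Big(\re\frac{Y'(L)\overline{Y(L)}}{\bar s}-|Y(L)|^2\Big).
\end{equation}

Now choose
\begin{equation}\label{choice}
\la_1=-\tfrac16+iv,\qquad v=\sqrt{\tfrac{37}{108}+p},\qquad s=-\la_1-\la_1^3 .
\end{equation}
Then $\re s=-p/2$ and $\tau=-v(\frac{13}{12}-v^2)\ne0$. Let $\la_2,\la_3$ be the other roots of $\la^3+\la+s$, and put
\[
w_j=\frac{\la_je^{-\la_jL}}{3\la_j^2+1},\qquad M=\frac{\sum_jw_j\la_j^{-2}}{\sum_jw_j}.
\]
In the appendices we check, using only $L>15.3$ and $0<p<\frac16$, that the roots are simple, that $\sum_jw_j\neq0$, and that
\begin{equation}\label{num}
|\la_1|^2<0.538,\qquad \re\frac{1+\la_1^2}{1+\bar\la_1^2}>0.65,\qquad |\la_1^2M-1|<0.105 .
\end{equation}
The solution of $Y'''+Y'+sY=0$ with $(Y,Y',Y'')(L)=(1,sM,0)$ is
\[
Y(x)=\sum_j\frac{\la_jsM+1+\la_j^2}{3\la_j^2+1}\,e^{\la_j(x-L)} .
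\]
As $1+\la_j^2=-s/\la_j$, we have $Y(0)=s\sum_jw_j(M-\la_j^{-2})=0$. So $Y$ solves \eqref{ode} with $g=0$. Finally,
\[
\re\frac{sM}{\bar s}=\frac1{|\la_1|^2}\re\Big(\frac{1+\la_1^2}{1+\bar\la_1^2}\,\la_1^2M\Big)>\frac{0.65-0.105}{0.538}>1,
\]
and \eqref{ident} gives $B(Y)>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loops}]
Let $Y$ solve \eqref{ode} with $g=0$ and $\tau\ne0$. Then $z(x,t)=\re(e^{st}Y(x))$ solves the linear system with $f=0$, $h_1=h_3=0$ and $h_2=\re(e^{st}Y'(L))$. Integration by parts gives $(s+p)\int_0^LY\va\,dx=0$, so $z(\cdot,t)\in\va^\perp$. Moreover, for some constant $c_Y\in\CC$,
\[
e^{pt}B(z(\cdot,t))=\tfrac12B(Y)+\re(c_Ye^{2i\tau t}).
\]

For $T>2T_1$ we build a trajectory $y$ in three pieces. On $[0,T_1]$ it goes from $0$ to $z(\cdot,0)$, by Proposition \ref{perp}. On $[T_1,T-T_1]$ it equals $z(\cdot,t-T_1)$. On the last interval it is driven to $0$ by the control $-\Psi_{T_1}W_0(T_1)z(\cdot,T-2T_1)$; this is allowed since $W_0$ preserves $\va^\perp$, by \eqref{mom}. The last piece has norm $O(e^{-pT/2})$, so its contribution to $Q_T$ is bounded. Therefore
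\[
Q_T(y)=\tfrac12e^{pT_1}B(Y)\,T+O(1)\qquad\text{as }T\to\infty .
\]
Lemma \ref{high} provides a $Y$ with $B(Y)<0$, and Lemma \ref{pos} one with $B(Y)>0$.
\end{proof}

\section{Nonlinear control systems}\label{sec4}

We deal first with the system \eqref{one} at a critical length.

\begin{proof}[Proof of Theorem \ref{th1}]
Fix $T>T_*$, and take $h^\pm,y^\pm$ from Proposition \ref{loops}. For $\theta\in[0,1]$ let $h^\theta=(1-\theta)h^-+\theta h^+$ and $y^\theta=S(0,h^\theta,0)$, so that $y^\theta|_{t=T}=0$. Let $P$ be the orthogonal projection onto $\va^\perp$. Put $d=\|y_0\|+\|y_T\|$, which we may assume positive, and let $\ep\ge\sqrt d$. For $v\in X_T$ define
\[
H(v)=\Psi_TP\big(y_T-S(y_0,0,-vv_x)|_{t=T}\big),\qquad
\Gamma_\theta(v)=\ep y^\theta+S(y_0,H(v),-vv_x).
\]
By Proposition \ref{wp} and \eqref{bil},
\begin{gather*}
\|H(v)\|_{L^2(0,T)}+\|\Gamma_\theta(v)-\ep y^\theta\|_{X_T}\le C(d+\|v\|_{X_T}^2),\\
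\|\Gamma_\theta(v_1)-\Gamma_\theta(v_2)\|_{X_T}\le C(\|v_1\|_{X_T}+\|v_2\|_{X_T})\|v_1-v_2\|_{X_T}.
\end{gather*}
For small $\ep$, the map $\Gamma_\theta$ is thus a contraction of the ball of radius $(1+\max_\pm\|y^\pm\|_{X_T})\ep$, uniformly in $\theta$. Its fixed point $y$ depends continuously on $\theta$ and solves \eqref{one} with $h_2=\ep h^\theta+H(y)$. It satisfies
\[
y|_{t=0}=y_0,\qquad Py|_{t=T}=Py_T,\qquad \|y-\ep y^\theta\|_{X_T}\le C\ep^2 .
\]
By \eqref{mom2},
\[
e^{pT}\big(y(\cdot,T)-y_T,\va\big)=\tfrac12\ep^2Q_T(y^\theta)+O(\ep^3+d).
\]
Take $\ep^2=Kd$ with a large fixed $K\ge1$, and then require $d\le\delta$ with $\delta$ small. The right side is negative for $\theta=0$ and positive for $\theta=1$, so it vanishes for some $\theta$. For this $\theta$ we have $y|_{t=T}=y_T$, and both $h_2$ and $y$ are $O(\sqrt d)$. The last assertion of the theorem follows from Theorem A and Proposition \ref{crit}(i).
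\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose that $y$ is such a solution, with $T\le1$. For $s=-\frac p2+i\tau$ put
\[
V_\tau=\int_0^Te^{-st}y(\cdot,t)\,dt,\qquad A^2=\int_0^Te^{pt}\|y(\cdot,t)\|^2dt .
\]
Then $V_\tau$ solves \eqref{ode} with
\[
g=-\eta e^{-sT}\va-\int_0^Te^{-st}yy_x\,dt,\qquad \|g\|_{L^1(0,L)}\le C(\eta+RA).
\]
Indeed, the corresponding statement is clear for smooth solutions of \eqref{lin}, and it passes to the limit by Proposition \ref{wp}. Plancherel's theorem gives
\[
2\pi\big(Q_T(y)+cA^2\big)=\int_\R\big(B(V_\tau)+c\|V_\tau\|^2\big)\,d\tau,
\]
where $c$ is the constant of Lemma \ref{high}. Since $\va(L)>0$, the integrand is at most $C\|V_\tau\|^2\le CTA^2$. Let $\tau_1\ge\tau_0$. We use this bound for $|\tau|\le\tau_1$ and Lemma \ref{high} for $|\tau|>\tau_1$, and obtain
\[
Q_T(y)+cA^2\le C\tau_1TA^2+C\tau_1^{-1/3}(\eta^2+R^2A^2).
\]
Choose $\tau_1$ large in terms of $R$, and then $T_0$ small, so that the terms in $A^2$ are absorbed. By \eqref{mom2},
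\[
2\eta\|\va\|^2\le Q_T(y)\le C\eta^2,
\]
which is false for small $\eta>0$.
\end{proof}

We come to the system with three inputs. From now on $L>0$ is arbitrary, and ``solution'' refers to the equation $y_t+y_x+y_{xxx}+yy_x=0$ without boundary conditions, unless \eqref{q} is named. Besides Theorem B we use two classical results.

\medskip
\noindent{\bf Theorem C} (Bona and Smith \cite{BS}; Kato \cite{Ka}, see also \cite{KF}): \emph{An initial value in $H^\infty(\R)$ generates a solution in $C^\infty(\R;H^\infty(\R))$, whose $L^2(\R)$ norm is constant. A compactly supported initial value in $L^2(\R)$ generates a solution which is smooth for $t>0$ and belongs to $C([0,T];L^2(J))\cap L^2(0,T;H^1(J))$ for every $T>0$ and every bounded interval $J$.}

\medskip
\noindent{\bf Theorem D} (Darboux--Crum formula \cite{Cr,MS}): \emph{Let $q$ be a smooth solution of \eqref{q} on $\R^2$. Let $f_1,\dots,f_N$ be smooth solutions of \eqref{pair} for distinct values of $k^2$. If $\Theta=\mathrm{Wr}(f_1,\dots,f_N)$ is positive, then $q-2\partial_x^2\log\Theta$ is a smooth solution of \eqref{q}.}

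\medskip
The key step is the following proposition. It says that the flow followed by any translation to the left can be approximated locally by exact solutions, with no extra time.

\begin{prop}\label{flush}
Let $u\in C^\infty(\R;H^\infty(\R))$ be a solution, and let $T>0$ and $d>0$. There are solutions $y_n\in C^\infty(\R^2)$ such that
\[
y_n(\cdot,0)\to u(\cdot,0),\qquad y_n(\cdot,T)\to u(\cdot+2d,T)\qquad\text{in }L^2_{loc}(\R).
\]
\end{prop}

\begin{proof}
Put $t_0=T/2$, and define the solution $q$ of \eqref{q} by $u(x,t)=-6q(x-t-d,t-t_0)$. It suffices to find smooth solutions $q_n$ of \eqref{q} on $\R^2$ such that
\begin{equation}\label{goal}
q_n(\cdot,-t_0)\to q(\cdot-d,-t_0),\qquad q_n(\cdot,t_0)\to q(\cdot+d,t_0)\qquad\text{in }L^2_{loc}(\R),
\end{equation}
and to set $y_n(x,t)=-6q_n(x-t,t-t_0)$. Let $R\ge1$ bound the $L^2(\R)$ norm of $q$. For large integers $n\ge16R^2$ put
\[
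N=\lfloor(e^d-1)n\rfloor,\qquad \kappa_j=n+j\quad(1\le j\le N).
\]
Then $\sum_j\kappa_j^{-1}\to d$ and $\sum_j\kappa_j^{-2}\to0$ as $n\to\infty$. The constants below do not depend on $n$.

\smallskip
\emph{Step 1: adding $N$ solitons.} With the functions $\psi_k$ of Lemma \ref{time}, let
\[
f_j=\psi_{\kappa_j}+(-1)^{j-1}\psi_{-\kappa_j},\qquad \Theta=\mathrm{Wr}(f_1,\dots,f_N).
\]
The alternating signs are the usual ones for inserting eigenvalues \cite{DT}. By multilinearity,
\[
\Theta=\sum_{\sigma\in\{\pm1\}^N}\Theta_\sigma,\qquad
\Theta_\sigma=\Big(\prod_j\sigma_j^{j-1}\Big)\mathrm{Wr}(\psi_{\sigma_1\kappa_1},\dots,\psi_{\sigma_N\kappa_N}).
\]
Apply \eqref{w1} with $k_j=\sigma_j\kappa_j$. For $i<j$ the factor $\sigma_j\kappa_j-\sigma_i\kappa_i+\theta_{ij}$ has the sign of $\sigma_j$, and its modulus lies between $\frac12$ and $Cn$. Hence every $\Theta_\sigma$ is positive on $\R^2$, and
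\begin{equation}\label{size}
2^{-N^2}\le\frac{\Theta_\sigma}{\prod_j\psi_{\sigma_j\kappa_j}}\le(Cn)^{N^2}.
\end{equation}
By Theorem D, $q_n=q-2\partial_x^2\log\Theta$ is a smooth solution of \eqref{q} on $\R^2$. Set
\[
\omega_\sigma=\Theta_\sigma/\Theta,\qquad m_\sigma=\partial_x\log\Theta_\sigma,\qquad q^\sigma=q-2\partial_x^2\log\Theta_\sigma .
\]
The weights $\omega_\sigma$ are positive with sum $1$. Differentiating $\log\sum_\sigma\Theta_\sigma$ twice gives
\begin{equation}\label{mix}
q_n=\sum_\sigma\omega_\sigma q^\sigma-\sum_{\sigma,\sigma'}\omega_\sigma\omega_{\sigma'}(m_\sigma-m_{\sigma'})^2 .
\end{equation}
By \eqref{w2} and \eqref{shift}, at every time,
\begin{equation}\label{each}
|m_\sigma|\le Cn^2,\qquad q^\sigma=D_{\sigma_N\kappa_N}\cdots D_{\sigma_1\kappa_1}q,\qquad \|q^\sigma\|_{L^2(\R)}=\|q\|_{L^2(\R)} .
\end{equation}

\smallskip
\emph{Step 2: one term dominates at $t=\pm t_0$.} Write $+$ and $-$ for the two constant sign vectors, and let $I$ be a bounded interval. By \eqref{growth}, for $x\in I$, $t=-t_0$, all $j$ and large $n$,
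\[
\psi_{-\kappa_j}/\psi_{\kappa_j}=\exp\big(-8\kappa_j^3t_0+O(\kappa_j^2)\big)\le e^{-4t_0n^3}.
\]
So \eqref{size} gives $\omega_\sigma\le\Theta_\sigma/\Theta_+\le(2Cn)^{N^2}e^{-4t_0n^3}$ there, for every $\sigma\ne+$. Each nonzero term of the double sum in \eqref{mix} contains such a weight. With \eqref{each} we obtain
\[
\|(q_n-q^+)(\cdot,-t_0)\|_{L^2(I)}\le C'n^4\,2^N(2Cn)^{N^2}e^{-4t_0n^3}.
\]
This tends to $0$, because $N^2\log n=O(n^2\log n)$. In the same way $\|(q_n-q^-)(\cdot,t_0)\|_{L^2(I)}\to0$.

\smallskip
\emph{Step 3: the dominant terms converge to translates.} Fix $t$. All the intermediate potentials in \eqref{each} have $L^2$ norm at most $R$, and translations are isometries of $H^{-2}(\R)$. The errors in \eqref{shift} therefore add up:
\[
\Big\|q^\pm(\cdot,t)-q\Big(\cdot\mp\sum_j\kappa_j^{-1},t\Big)\Big\|_{H^{-2}(\R)}\le CR\sum_j\kappa_j^{-2}\to0 .
\]
So $q^\pm(\cdot,t)\to q(\cdot\mp d,t)$ in $H^{-2}(\R)$, and hence weakly in $L^2(\R)$. By \eqref{each}, the $L^2$ norms equal that of the limit. The convergence is thus strong in $L^2(\R)$. Together with Step 2, this proves \eqref{goal}.
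\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $J=(-1,L+1)$. Say that $v_0\in L^2(J)$ is \emph{joined} to $v_1\in L^2(J)$ in time $T'$ if some solution in $C([0,T'];L^2(J))\cap L^2(0,T';H^1(J))$ takes these values at $t=0$ and $t=T'$. Such solutions can be concatenated, since they are continuous in time. By Lemma \ref{trace}, it is enough to join the extensions by zero of $y_0$ and $y_T$ in time $T$. The reflection $(x,t)\mapsto(L-x,T-t)$ preserves both $J$ and the equation. So it is enough to join an arbitrary $v_0\in L^2(J)$ to $0$ in time $T/2$. We do it in four stages, each of length $T'=T/8$.

First extend $v_0$ by zero to $\R$. By Theorem C, it is joined in time $T'$ to the restriction of some $v_1\in C_c^\infty(\R)$. Let $w\in C^\infty(\R;H^\infty(\R))$ be the solution with $w(\cdot,0)=v_1$.

Apply Theorem B on the interval $J$, once to $w$ and once to the zero solution. We get $\delta>0$ such that, in time $T'$,
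\begin{itemize}
\item[(a)] $v_1$ is joined to every $v_2$ with $\|v_2-w(\cdot,T')\|_{L^2(J)}<\delta$;
\item[(b)] every $v_3$ with $\|v_3\|_{L^2(J)}<\delta$ is joined to $0$.
\end{itemize}

Since $w(\cdot,2T')\in L^2(\R)$, we can fix $d$ so large that $\|w(\cdot+2d,2T')\|_{L^2(J)}<\delta$. Apply Proposition \ref{flush} to $u(x,t)=w(x,t+T')$, with the time $T'$ and this $d$. For large $n$, the state $v_2=y_n(\cdot,0)$ is as in (a) and the state $v_3=y_n(\cdot,T')$ is as in (b). They are joined in time $T'$ by $y_n$ itself. The chain $v_0,v_1,v_2,v_3,0$ takes the time $4T'=T/2$.
\end{proof}

\section{Concluding remarks}\label{sec5}

Combined with \cite{CRZ}, our results give the following picture of the system \eqref{kdv}.

\begin{description}
\item[(i)] With $h_2$ alone, local exact controllability holds in every time if $L\notin\FF$, and in large time if $L=L_n$ with $n\ge2$.
\item[(ii)] With $h_2$ alone and $L\in\FF$, trajectories of bounded size cannot reach a full neighborhood of the origin in a short time.
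\item[(iii)] With three inputs, exact controllability holds for all lengths, all times and all data in $L^2(0,L)$.
\end{description}

The hypothesis $n\ge2$ enters only through Lemma \ref{pos}. Theorem \ref{th1} would hold at $L_0$ or $L_1$ if $B$ were positive on some solution of \eqref{ode} with $g=0$. We do not know whether this happens.

\begin{open}
Is \eqref{one} locally exactly controllable in some time when $L=L_0$ or $L=L_1$?
\end{open}

The solitons in Proposition \ref{flush} enter at $x=0$ and leave at $x=L$, so our construction needs inputs at both ends. Also, the limit $n\to\infty$ in its proof gives no explicit bound on the controls.

\begin{open}
Does Theorem \ref{th3} hold with two inputs? With three, how does the least norm of the controls depend on $T$ and on the data?
\end{open}

\section{Appendices}

\subsection{Proof of Lemma \ref{trace}}

Take $\chi\in C_c^\infty(J)$ equal to $1$ near $[0,L]$. On the whole line, $z=\chi y$ satisfies $z_t+z_{xxx}=f+g_x$, where
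\[
f=\chi'''y-\chi(y_x+yy_x)\in L^1(0,T;L^2(\R)),\qquad g=3\chi'y_x\in L^2(\R\times(0,T)).
\]
By Duhamel's formula $z=z_1+z_2$, where $z_1$ is produced by the initial value and by $f$, and $z_2$ by $g_x$.

For $j=0,1,2$, the map $v\mapsto\partial_x^je^{-t\partial_x^3}v$ is bounded from $L^2(\R)$ to $C_b(\R_x;H^{\frac{1-j}3}(0,T))$. This is the sharp Kato smoothing estimate \cite{KPV}, obtained from Plancherel's theorem in $t$ after the substitution $\tau=\xi^3$. Multiplication by the indicator function of an interval is uniformly bounded on $H^{\frac{1-j}3}(0,T)$. Minkowski's inequality therefore gives the claimed regularity for $z_1$.

For $z_2$, extend $g$ by zero to $t>T$ and take the Laplace transform at $s=1+i\tau$. We get $\hat z_2=G_s'*\hat g$, where $G_s$ is the decaying fundamental solution of $\partial_x^3+s$. On each half-line $G_s$ is a sum of decaying terms $\pm e^{\la x}/(3\la^2)$ with $\la^3=-s$. So $|\partial_x^{j+1}G_s(x)|\le|s|^{(j-1)/3}$ for $x\ne0$. The support of $\hat g(\cdot,s)$ lies in a fixed compact set disjoint from $[0,L]$. Hence
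\[
|s|^{\frac{1-j}3}|\partial_x^j\hat z_2(x,s)|\le C\|\hat g(\cdot,s)\|_{L^2(\R)},\qquad x\in[0,L].
\]
Plancherel's theorem and dominated convergence give the claimed regularity for $z_2$.

Finally, mollify $y$ in time. On any $[t_1,t_2]\subset(0,T)$ the result is smooth in $t$ with values in $H^3(0,L)$. It solves the linear equation with the mollified traces as inputs and the mollification of $-yy_x$ as source. By Proposition \ref{wp} and its analogue for \eqref{dir}, we may remove the mollification and then let $t_1\to0$ and $t_2\to T$. This identifies $y$ with the solution of either boundary value problem. \qed

\subsection{Proof of Proposition \ref{crit}}

(i) Let $z_j=\xi_j+i\zeta_j$ satisfy \eqref{F}, and regard $\xi,\zeta$ as vectors of $\R^3$. Both are orthogonal to $(1,1,1)$. From $\sum_jz_j^2=-2L^2$ we get $\xi\perp\zeta$ and $|\zeta|>|\xi|$. Also $\xi_j^2+\zeta_j^2=ce^{\xi_j}$ with $c>0$ independent of $j$. If $\xi=0$, the $\zeta_j$ would be three numbers $\pm\sqrt c$ with sum zero, which is impossible. So $\xi/|\xi|$, $\zeta/|\zeta|$ and $(1,1,1)/\sqrt3$ form an orthonormal basis, and $\xi_j^2/|\xi|^2+\zeta_j^2/|\zeta|^2=\frac23$. Each $\xi_j$ is thus a zero of the strictly convex function
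\[
x\mapsto ce^x+\big(|\zeta|^2/|\xi|^2-1\big)x^2-\tfrac23|\zeta|^2 .
\]
Two of the $\xi_j$ must coincide. After relabeling, $\xi=(a,a,-2a)$ with $a\neq0$, and orthogonality gives $\zeta=(b,-b,0)$, with $b>0$. The conditions \eqref{F} are now equivalent to
\[
L^2=b^2-3a^2,\qquad (a+ib)^2e^{-a-ib}=4a^2e^{2a}.
\]
Equality of the moduli means $a^2+b^2=4a^2e^{3a}$. So $L^2=4a^2(e^{3a}-1)$, which forces $a>0$ and $b=a\gamma(a)$. In particular, $L$ determines the triple $(z_j)$ up to order. Equality of the arguments means $F(a)\in2\pi\mathbb Z$.

We have $F(0)=-2\pi/3$, $F(a)\to\infty$ as $a\to\infty$, and $F'=\gamma-3/\gamma+a\gamma'>0$ for $a>0$. This gives the description of $\FF$. Also $L_n<b=2\pi n+2\arctan\gamma(a_n)<(2n+1)\pi$.

\smallskip
(ii) The numbers $\mu_j=z_j/L$ are the three distinct roots of $\mu^3+\mu+p$, with $\mu_3=-\nu$. They satisfy $e^{\mu_jL}=K\mu_j^2$, where $K=e^{-2a}/\nu^2>0$. Write $\hat\phi(\mu)=\int_0^L\phi e^{-\mu x}dx$. If $\phi\in H^3(0,L)$ and $\phi(0)=\phi'(0)=0$, then
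\begin{equation}\label{lap}
\widehat{\phi'''+\phi'}=(\mu^3+\mu)\hat\phi-\phi''(0)+e^{-\mu L}\big(\phi(L)+\phi''(L)+\mu\phi'(L)+\mu^2\phi(L)\big).
\end{equation}
For $\phi=\va$, the quadratic polynomial in parentheses therefore agrees with $K\mu^2$ at the three points $\mu_j$. Hence $\va\in E$ and $\va(L)=K>0$.

Let $\phi\in E\setminus\{0\}$ satisfy $\phi'''+\phi'+\tilde p\phi=0$ with $\tilde p\in\CC$. Then $\phi''(0)\ne0$. By \eqref{lap}, $\phi(L)\mu^2e^{-\mu L}=\phi''(0)$ at every root of $\mu^3+\mu+\tilde p$. These roots, counted with multiplicity and multiplied by $L$, satisfy \eqref{F}. By (i), $\tilde p=p$, and so $\phi=\phi''(0)\va$.

Suppose that $\phi\in E$ and $\phi'''+\phi'+p\phi=\va$. By \eqref{lap}, $\hat\va(\mu_j)=\phi(L)/K-\phi''(0)$ does not depend on $j$. On the other hand, \eqref{lap} gives $(\mu^3+\mu+p)\hat\va(\mu)=1-K\mu^2e^{-\mu L}$. Differentiating at $\mu_j$, we find
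\[
\hat\va(\mu_j)=\frac{L-2/\mu_j}{3\mu_j^2+1}=\frac{2-L\mu_j}{2\mu_j+3p}.
\]
This M\"obius function of $\mu_j$ is injective, since $3pL+4\ne0$. The three values are therefore distinct, a contradiction.

\smallskip
(iii) We have $40<e^{3.69}<40.05$, so $12.6<\gamma(1.23)<12.62$. Then $F(1.23)<15.53-2.98<4\pi$. For $n\ge2$ it follows that $a_n>1.23$. Hence $L>2.46\sqrt{39}>15.3$ and $\nu=(e^{3a_n}-1)^{-1/2}<39^{-1/2}$, which gives $p<0.165<\frac16$. \qed

\subsection{Proof of the inequalities \eqref{num}}

Recall \eqref{choice} and Proposition \ref{crit}(iii). We have $\frac{37}{108}<v^2<\frac{55}{108}$, so
\[
0.58<v<0.72,\qquad 0.37<|\la_1|^2=\tfrac{10}{27}+p<0.538 .
\]
Next, $1+\la_1^2=(\frac{37}{54}-p)-\frac{iv}3$. Its argument $\vartheta$ satisfies $\tan^2\vartheta<\frac{55}{972}\big(\frac{27}{14}\big)^2<0.211$. Hence $\cos2\vartheta>0.789/1.211>0.65$, which is the second inequality in \eqref{num}.

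The other two roots are $-\la_1/2\pm i\sqrt{1+3\la_1^2/4}$. Write the square root as $\alpha-i\beta$ with $\alpha>0$. Then
\[
\alpha^2-\beta^2=\tfrac{55}{72}-\tfrac34p,\qquad \beta=\frac v{8\alpha}.
\]
These relations give, one after the other, $\alpha^2>\frac{23}{36}$ (so $\alpha>0.79$), $\beta<0.112$, $\alpha<0.89$ and $\beta>0.08$. The roots are
\[
\la_2=\tfrac1{12}+\beta+i\big(\alpha-\tfrac v2\big),\qquad \la_3=\tfrac1{12}-\beta-i\big(\alpha+\tfrac v2\big),
\]
and they satisfy
\begin{gather*}
\re\la_2>0.163,\qquad 0.21<|\la_2|^2<0.4,\qquad |\re\la_3|<0.03,\qquad |\im\la_3|>1.08,\\
\re(\la_2-\la_1)>0.33,\qquad \re(\la_3-\la_1)>0.138 .
\end{gather*}
In particular the three roots are distinct.

Put $d_j=|3\la_j+\la_j^{-1}|$, so that $|w_j|=e^{-L\re\la_j}/d_j$. From $3\la_1^2+1=(\frac1{18}-3p)-iv$ we get
\[
d_1^2<1+\frac{16/81-1/36}{0.37}<1.21^2 .
\]
Moreover,
\[
d_2\ge(3+|\la_2|^{-2})\re\la_2>0.89,\qquad d_3\ge3|\la_3|-|\la_3|^{-1}>2.3 .
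\]
As $L>15.3$,
\[
\Big|\frac{w_2}{w_1}\Big|<\frac{1.21}{0.89}\,e^{-5.04}<0.009,\qquad
\Big|\frac{w_3}{w_1}\Big|<\frac{1.21}{2.3}\,e^{-2.11}<0.064 .
\]
Thus $|\sum_jw_j|>0.927|w_1|$.

We have $|\la_1^2/\la_2^2-1|<0.538/0.21+1<3.6$. The roots $\la_1$ and $\la_3$ make angles less than $0.29$ and $0.03$ with the imaginary axis. So $\la_1^2/\la_3^2$ has modulus less than $1$ and argument in $(-\frac\pi3,\frac\pi3)$, and hence $|\la_1^2/\la_3^2-1|\le1$. We conclude that
\[
|\la_1^2M-1|=\frac{\big|\sum_{j=2,3}w_j(\la_1^2/\la_j^2-1)\big|}{|\sum_jw_j|}<\frac{0.009\cdot3.6+0.064}{0.927}<0.105,
\]
which is the last inequality in \eqref{num}. \qed

\end{document}
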